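# Doubly exponential bounds for Hilbert's 17th problem and the Positivstellensatz, with an application to the moment-SOS hierarchy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an infeasible system of $m$ polynomial inequalities of degree $d$ in $n$ variables has a Positivstellensatz certificate of degree $(md)^{2^{O(n)}}$. In particular, a nonnegative polynomial is a sum of squares of rational functions of degree $d^{2^{O(n)}}$. The best previous bounds were towers of five exponentials. We also bound the bit size of the certificates. As a consequence, in fixed dimension the Lasserre and Hol–Scherer hierarchies reach accuracy $\varepsilon$ at a degree that is polynomial in the input size and has the optimal dependence on $\varepsilon$.

## 1. Introduction

### 1.1 Previous results

Let $B^n$ be the unit ball and $\|\cdot\|$ the supremum norm on it. Let $f$ be a polynomial and $G$ a symmetric $m\times m$ polynomial matrix, both of degree at most $d$. Put
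$$\mathcal X=\{x\in B^n:G(x)\succeq0\},\qquad f_{\min}=\min_{\mathcal X}f .$$
Let $Q_r=Q_r(G)$ be the set of sums of terms $p^2$, $(1-|x|^2)q^2$ and $v^\top Gv$, where $v$ is a polynomial vector and $2\deg p$, $2\deg q+2$, $2\deg v+d$ are at most $r$. These cones define the Hol–Scherer hierarchy [18]. For diagonal $G$ it is Lasserre's hierarchy. How large must $r$ be for $f-f_{\min}+\varepsilon\|f\|$ to lie in $Q_r$?

The explicit bounds in the literature have the form $\varepsilon^{-O_n(1/L)}$, where $L\le1$ is a Łojasiewicz exponent. See [1, 2, 10] for scalar constraints, Huang [12] for matrix constraints, and Tran and Toh [19] for a smaller matrix hierarchy. Since $1/L$ can be at least $d$, these bounds are exponential in $d$ even for fixed $n$.

For scalar constraints, Zhao and Gan [20] and Blomenhofer et al. [4] recently showed that the optimal dependence on $\varepsilon$ is $\varepsilon^{-1/2}\log^2(1/\varepsilon)$. Their theorems have unspecified constants depending on the constraints. In [20] the constant comes from the Krivine–Stengle Positivstellensatz.

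This leads to a much older problem: bounding the degrees in the Positivstellensatz and in Hilbert's 17th problem. To my knowledge, the best general bounds are those of Lombardi, Perrucci and Roy [15]. They are towers of five exponentials. For Hilbert's 17th problem the bound is
$$2^{2^{2^{d^{4^n}}}}.$$
Hilbert obtained a polynomial bound for $n=2$ in 1893. I know of no earlier bound polynomial in $d$ for any $n\ge3$. Grigoriev and Vorobjov [9] proved a lower bound for the Positivstellensatz that is singly exponential in $n$.

### 1.2 New results

Throughout, $m,n,\tau\ge1$ and $d\ge2$. The letter $C$ and the constants in $O(\cdot)$ are absolute.

**Theorem 1.** *Let $\mathbb K$ be an ordered field with real closure $R$. Let $g_1,\dots,g_m,h\in\mathbb K[x_1,\dots,x_n]$ have degree at most $d$, and put $N=(md)^{2^{Cn}}$. If no point of $R^n$ satisfies $g_1\ge0,\dots,g_m\ge0$, $h\ne0$, then there is an identity*
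$$h^{2e}+\sum_{j=1}^{t}c_j\,p_j^2\prod_{i\in I_j}g_i=0,\qquad c_j\in\mathbb K_{>0},\quad p_j\in\mathbb K[x],\quad I_j\subseteq\{1,\dots,m\},\tag{1}$$
*in which $e$, $t$ and the degree of every summand are at most $N$.*

*If the input has integer coefficients of bit size at most $\tau$, then the $c_j$ and the coefficients of the $p_j$ can be taken rational, of bit size at most $N\tau$.*

This covers all systems of sign conditions. An equation is a pair of inequalities, and $g>0$ is encoded by $g\ge0$ together with a factor $g$ in $h$. The $p_j$ are products of members of an explicit list of polynomials, so finding (1) is a linear programming problem.

Taking $g_1=-f$ and $h=f$ gives the following.

**Corollary 2 (Hilbert's 17th problem).** *If $f$ has degree at most $d$ and is nonnegative on $R^n$, then $\sigma_1f=f^{2e}+\sigma_0$, where $\sigma_0,\sigma_1$ are sums of squares in $R[x]$ and all terms have degree at most $d^{2^{Cn}}$. Hence $f$ is a sum of squares of rational functions of degree $d^{2^{O(n)}}$.*

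**Theorem 3.** *Let $\mathcal X\neq\emptyset$ and $0<\varepsilon\le1/2$. Then*
$$f-f_{\min}+\varepsilon\|f\|\in Q_r\qquad\text{for all }\ r\ge (md)^{2^{Cn}}\,\varepsilon^{-1/2}\,\ell^2$$
*in each of the following cases.*

*(a) The coefficients of $f$ and $G$ are integers of bit size at most $\tau$, and $\ell=\tau+\log(1/\varepsilon)$.*

*(b) The coefficients are real, and on $B^n$ we have $-I\preceq G\preceq I$ and $\operatorname{dist}(x,\mathcal X)\le c\max\{0,-\lambda_{\min}(G(x))\}^L$, with $c\ge1$ and $0<L\le1$. Here $\ell=L^{-1}\log(c/\varepsilon)$.*

Thus, for fixed $n$, a semidefinite program of size polynomial in $m,d,\tau,1/\varepsilon$ always suffices, with no regularity assumption. The dependence on $\varepsilon$ is optimal by the examples in [4, 20].

I do not obtain a singly exponential bound, so one exponential still separates Theorem 1 from the lower bound of [9].

### 1.3 Method

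The proof of Theorem 1 studies the *arguments* of polynomials at *complex* points.

- Section 2 constructs a family of polynomials with the following property. If all members take nearly real values at a complex point, then the same signs occur at a real point. The family is a stratifying family in the style of Thom's lemma [5, Ch. 9]. The use of holomorphic discs is related to the complex cells of Binyamini and Novikov [3].
- Section 3 shows that polynomials which never have simultaneously small arguments satisfy a relation with nonnegative coefficients. Its degree is bounded independently of their coefficients. The qualitative criterion for such relations is due to Einsiedler and Tuncel [7], in the tradition of Pólya and Handelman. We use weights of Chow forms as in [13], and we estimate distances by Chow forms as Nesterenko and Philippon do.

Section 4 combines the two statements, and Section 5 proves Theorem 3.

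### 1.4 Standard facts

The degree of a variety is the sum of the degrees of its irreducible components.

**(F1)** [11] An irreducible $Z\subseteq\mathbb C^n$ is the zero set of polynomials of degree at most $\deg Z$. Its intersection with a hypersurface of degree $\delta$ has degree at most $\delta\deg Z$. Consequently, the closure of its image under $(p_1/q,\dots,p_s/q)$, with all degrees at most $\delta$, has degree at most $\delta^{\dim Z}\deg Z$. The Zariski and Euclidean closures of the image coincide. In particular, $n+1$ polynomials of degree at most $\delta$ on $\mathbb C^n$ satisfy a nonzero relation of degree at most $\delta^n$.

**(F2)** [14] Let $f_i,\Psi\in\mathbb R[x]$ with $\deg f_i\le\delta$ and $\delta\geq 2$. If $\Psi$ vanishes at the common complex zeros of the $f_i$, then $\Psi^\nu=\sum a_if_i$ with $a_i\in\mathbb R[x]$, $\nu\le\delta^{O(n)}$ and $\deg a_i\le(1+\deg\Psi)\delta^{O(n)}$.

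**(F3)** [17] A family of $S$ polynomials of degree at most $\delta$, $\delta\ge 2$, realizes at most $(S\delta)^{O(n)}$ sign patterns on $\mathbb R^n$.

**(F4)** (Lelong; see [6].) Let $Y\subseteq\mathbb C^S$ be irreducible of dimension $k$, and let $c_k$ be the volume of the unit ball of $\mathbb C^k$. The $2k$-volume of $Y$ in a ball of radius $r$ is at most $c_kr^{2k}\deg Y$. It is at least $c_kr^{2k}$ if the centre lies on $Y$.

**(F5)** [8, Ch. 3] An irreducible $\overline V\subset\mathbb P^s$ of dimension $k$ and degree $\delta$ has a Chow form $F(\Lambda)$. This is a polynomial in a $(k+1)\times(s+1)$ matrix $\Lambda$. It vanishes exactly when $\ker\Lambda$ contains a point of $\overline V$, and $F(g\Lambda)=(\det g)^\delta F(\Lambda)$. With all rows but the first fixed, it is zero or a product of $\delta$ evaluations of the first row at points of $\overline V$.

We also use the following observation repeatedly.

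**(F6)** If $q\ge1$ nonzero complex numbers sum to zero, the ratio of the two largest moduli is at most $q-1$.

## 2. A complex Thom lemma

Write $\mathrm i=\sqrt{-1}$. Call $c\in\mathbb C$ *$\theta$-real* if $|\operatorname{Im}c|\le\theta|c|$. In particular, $0$ is $\theta$-real.

**Lemma 4.** *Let $0\ne p\in\mathbb R[y]$ and $0<\theta\le1/8$. If $p^{(k)}(\zeta)$ is $\theta$-real for all $k\ge0$, then $|\operatorname{Im}\zeta|\le3\theta|\zeta-\lambda|$ for every complex root $\lambda$ of $p$.*

*Proof.* We may assume $\sigma=\bar\zeta-\zeta\ne0$. Put $a_k=p^{(k)}(\zeta)\sigma^k$. Taylor's formula gives
$$\Big|\sum_{j\ge1}\frac{a_{k+j}}{j!}\Big|=|\sigma|^k\,|p^{(k)}(\bar\zeta)-p^{(k)}(\zeta)|\le2\theta|a_k|.$$
We claim that $|a_{k+1}|\le4\theta|a_k|$. This is clear for $k\ge\deg p$. If it holds for all indices above $k$, then $|a_{k+j}|\le2^{1-j}|a_{k+1}|$ for $j\ge 1$. The left side of the display is then at least $|a_{k+1}|/2$, which proves the claim for $k$.

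Hence $a_0\ne0$ and
$$1=|p(\lambda)/p(\zeta)-1|\le\exp(4\theta|\lambda-\zeta|/|\sigma|)-1.$$
Now use $|\sigma|=2|\operatorname{Im}\zeta|$ and $2/\log2<3$. ∎

A *tower* is a union $\mathcal F$ of finite sets $\mathcal F_j\subset\mathbb R[x_1,\dots,x_j]$, $1\le j\le n$, with the following properties.

- **(T1)** Each $u\in\mathcal F_j$ has positive degree and constant leading coefficient in $x_j$.
- **(T2)** For $u\in\mathcal F_j$, the derivative $\partial u/\partial x_j$ is constant or lies in $\mathcal F_j$.
- **(T3)** Let $P_j=\prod_{u\in\mathcal F_j}u$. Every coefficient in $y$ of $\operatorname{Res}_{x_j}\big(P_j(\dots,x_j),P_j(\dots,x_j+y)\big)$ is constant or lies in $\mathcal F_{j-1}$.

Towers over other ordered fields are defined in the same way.

**Lemma 5.** *Let a finite set of nonconstant polynomials over $\mathbb K$ have degree sum at most $\Sigma$, where $\Sigma\ge2$. After a change of variables in $GL_n(\mathbb Z)$, it lies in a tower over $\mathbb K$ with degree sum at most $\Sigma^{8^n}$. For integer input of bit size $\tau$, the tower and the change of variables have bit size $\tau\Sigma^{2^{O(n)}}$.*

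*Proof.* Choose $a\in\{0,\dots,\Sigma\}^{n-1}$ such that no leading form vanishes at $(a,1)$. Substitute $x_i\mapsto x_i+a_ix_n$ for $i<n$. Adding all nonconstant $x_n$-derivatives gives $\mathcal F_n$, with degree sum at most $\Sigma^2$.

The resultant in (T3) has total degree at most $\Sigma^4$. Its nonconstant coefficients therefore have degree sum at most $\Sigma^8$. Repeat the construction with them in $n-1$ variables. Later substitutions preserve the properties already obtained.

At a stage with degree sum $\Sigma'$, the derivatives, products and Sylvester determinant multiply the bit size by $(n\Sigma')^{O(1)}$. Each substitution adds at most $\Sigma^{2^{O(n)}}$ bits. ∎

**Proposition 6.** *Let $\mathcal F$ be a tower over $\mathbb R$ with degree sum at most $D$, where $D\ge2$. Put $\theta=D^{-23\cdot2^n}$. Suppose that $z\in\mathbb C^n$ and that $u(z)$ is $\theta$-real for every $u\in\mathcal F$. Then some $a\in\mathbb R^n$ satisfies*
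$$|u(a)-u(z)|\le\tfrac12|u(z)|\qquad(u\in\mathcal F).$$
*In particular, $u(a)$ has the sign of $\operatorname{Re}u(z)$, and $u(a)=0$ exactly when $u(z)=0$.*

*Proof.* For a holomorphic function $\phi$ write $\phi^*(t)=\overline{\phi(\bar t)}$. Put $R_j=D^{23\cdot2^{n-j}-22}$, so that $R_n=D$ and $R_{j-1}=D^{22}R_j^2$. We construct, by induction on $j$, a holomorphic map $\gamma=(\gamma_1,\dots,\gamma_j)$ on $|t|<R_j$ such that
$$\gamma^*=\gamma,\qquad\gamma(\mathrm i)=(z_1,\dots,z_j),\qquad|u(\gamma(t))-u(z)|\le\tfrac12|u(z)|\quad(u\in\mathcal F_1\cup\dots\cup\mathcal F_j).\tag{2}$$
For $j=n$, the point $a=\gamma(0)$ proves the proposition.

Suppose $\gamma'=(\gamma_1,\dots,\gamma_{j-1})$ is given. If $\mathcal F_j$ is empty, take $\gamma_j=\operatorname{Re}z_j+t\operatorname{Im}z_j$. Otherwise put $\kappa=1/(200D^2R_j)$, and note that $\theta\le\kappa$.

*Step 1: the roots are holomorphic.* Let $\lambda_b$ be the roots of $P_j(\gamma'(t),\cdot)$, with multiplicity. Up to a constant factor, the resultant in (T3) is
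$$\prod_{b,b'}(y+\lambda_b-\lambda_{b'})=\sum_ke_k(t)y^k.$$
By (2), $|e_k(t)-e_k(\mathrm i)|\le\frac12|e_k(\mathrm i)|$. So the order of vanishing at $y=0$ does not depend on $t$. This order counts the ordered pairs of equal roots, and it would drop if a multiple root split.

Thus the roots are locally holomorphic. By simple connectivity they are holomorphic functions $\phi_b$ on $|t|<R_{j-1}$, any two of which are identical or nowhere equal. Each $u(\gamma'(t),x_j)$ with $u\in\mathcal F_j$ is a constant times a fixed product of at most $D$ factors $x_j-\phi_b(t)$.

*Step 2: their differences vary slowly.* Let $\delta=\phi_b-\phi_{b'}$ be nonzero. Apply (F6) to $\sum e_k\delta^k=0$. It shows that $\log|\delta(t)|$ is within $\log(3D^2)$ of one of the at most $D^4$ numbers
$$(l-k)^{-1}\log|e_k(\mathrm i)/e_l(\mathrm i)|,\qquad k<l,\quad e_k(\mathrm i)e_l(\mathrm i)\neq0.$$
The disc is connected, so $\log|\delta|$ varies by at most $2D^4\log(3D^2)\le D^8$. The Borel–Carathéodory inequality gives $|\log(\delta(t)/\delta(0))|\le4D^8R_j/R_{j-1}$ for $|t|<R_j$. Hence
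$$|\delta(t)-\delta(t')|\le\kappa|\delta(t')|\qquad(|t|,|t'|<R_j).\tag{3}$$
This also holds for $\delta=0$.

*Step 3: move $z_j$ along the nearest root.* Put $r_b=|z_j-\phi_b(\mathrm i)|$. Let $\phi$ be a root attaining $r=\min_b r_b$, and put $\psi=\phi+z_j-\phi(\mathrm i)$. By (3),
$$\big|(\psi-\phi_b)(t)-(z_j-\phi_b(\mathrm i))\big|\le2\kappa r_b.\tag{4}$$
A relative error $\epsilon\le1/D$ in each of at most $D$ factors causes a relative error at most $2D\epsilon$ in their product. Therefore
$$|u(\gamma'(0),\psi(0))-u(z)|\le4D\kappa|u(z)|\qquad(u\in\mathcal F_j),$$
and $u(\gamma'(0),\psi(0))$ is $5D\kappa$-real.

The point $\gamma'(0)$ is real. By (T2), Lemma 4 applies at $\psi(0)$ to a polynomial $u(\gamma'(0),\cdot)$ having the root $\phi(0)$. It gives $|\operatorname{Im}\psi(0)|\le15D\kappa r$. In particular $|(\phi-\phi^*)(0)|\le4r$.

Since $\gamma'^*=\gamma'$, the function $\phi^*$ is also one of the roots. Moreover, $\psi-\psi^*$ differs from $\phi-\phi^*$ by a constant. Thus (3) gives
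$$|(\psi-\psi^*)(t)|\le30D\kappa r+4\kappa r\le32D\kappa r\qquad(|t|<R_j).$$

*Step 4: symmetrize.* Put
$$\gamma_j=\frac{\psi+\psi^*}{2}+t\,\frac{\psi-\psi^*}{2\mathrm i}.$$
Then $\gamma_j^*=\gamma_j$, $\gamma_j(\mathrm i)=z_j$ and $|\gamma_j-\psi|\le32DR_j\kappa r$. By (4), each factor $\gamma_j(t)-\phi_b(t)$ differs from $z_j-\phi_b(\mathrm i)$ by at most $33DR_j\kappa r_b$. The relative error in each $u\in\mathcal F_j$ is at most $66D^2R_j\kappa<1/2$. This proves (2). ∎

## 3. Relations with nonnegative coefficients

Arguments of complex numbers are taken in $(-\pi,\pi]$.

**Theorem 7.** *Let $Z\subseteq\mathbb C^n$ be irreducible, and let $w_1,\dots,w_s$ be polynomials, none vanishing identically on $Z$. Let the integer $D\ge2$ bound $s$, $\deg Z$ and all $\deg w_i$. Put $Z^\circ=Z\setminus\{w_1\cdots w_s=0\}$, and suppose that*
$$\max_i|\arg w_i(z)|\ge1/D\qquad\text{for all }z\in Z^\circ.$$
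*Then some nonzero polynomial $P$ with nonnegative real coefficients and degree at most $D^{2^{O(n)}}$ satisfies $P(w_1,\dots,w_s)=0$ on $Z$.*

We first treat varieties that stay away from a real cube. We then reduce to that case by a monomial map.

### 3.1 Varieties away from a cube

**Lemma 8.** *Let $Y\subset\mathbb C^S$ be irreducible, of dimension at most $n$ and degree at most $\Delta$. Suppose that $\operatorname{dist}(Y,[0,1]^S)\ge\delta$, where $0<\delta\le1$. Then, for some $N\le(2S\Delta/\delta)^{O(n)}$, a polynomial*
$$\sum_{\alpha\in\{0,\dots,N\}^S}c_\alpha\prod_i t_i^{\alpha_i}(1-t_i)^{N-\alpha_i},\qquad\text{with all }c_\alpha>0,$$
*vanishes on $Y$.*

*Proof.* Put $k=\dim Y<S$ and $\rho=\Delta^{-1}(16S^2)^{-n-1}$.

*Step 1: local equations.* For each $a\in[0,1]^S$ we find a real polynomial $P_a$ of degree at most $2\Delta$ that vanishes on $Y$ and has no zero in the complex ball $|t-a|<\rho\delta$. After translating and scaling, we may assume that $a=0$, $\delta=1$ and $|y|\ge1$ on $Y$.

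Let $\mathcal N$ be a maximal $\rho$-separated subset of $Y$. By (F4), it has at most $\Delta(2^{l+3}/\rho)^{2k}$ points with $2^l\le|y|<2^{l+1}$. Let $A$ be a $(k+1)\times S$ matrix with independent entries, uniform in the unit disc. Its operator norm is at most $S$. Some coordinate of $y$ has modulus at least $|y|/\sqrt S$, so
$$\Pr\big[|Ay|\le2S\rho\big]\le(4S^3\rho^2/|y|^2)^{k+1}.$$
The sum of these bounds over $\mathcal N$ is at most $\frac43\Delta\,64^k(4S^3)^{k+1}\rho^2<1$. Also, $A$ is almost surely injective on the tangent space at a given smooth point of $Y$.

So for some $A$ we have $|Ay|\ge S\rho$ on all of $Y$, and the closure of $AY$ is a hypersurface in $\mathbb C^{k+1}$ of degree at most $\Delta$. Compose its equation with $A$, and multiply by the polynomial with conjugate coefficients. This gives $P_a$.

Return to the original coordinates and normalize $P_a(a)=1$. Factoring $P_a$ on lines through $a$ gives
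$$|P_a(t)-1|\le\exp\Big(K\sum_i|t_i-a_i|\Big)-1,\qquad K=2\Delta/(\rho\delta).$$

*Step 2: gluing.* Put $M=\lceil(5SK)^2\rceil$. For $t\in[0,1]^S$, let $X$ have independent coordinates $X_i\sim\operatorname{Bin}(M,t_i)/M$. Then $P(t)=\mathbb E\,P_X(t)$ is a polynomial in the ideal generated by the $P_a$. Its degree in each variable is at most $e=M+2\Delta$.

By Cauchy–Schwarz and Hoeffding's lemma,
$$\mathbb E\exp(K|X_i-t_i|)\le1+K\,\mathbb E\big[|X_i-t_i|\exp(K|X_i-t_i|)\big]\le1+\frac{K}{2\sqrt M}\Big(2\exp\frac{K^2}{2M}\Big)^{1/2}\le1+\frac1{5S}.$$
Hence $|P-1|\le1/4$ on the cube.

*Step 3: positive coefficients.* Put $N=Se^4$. The Bernstein operator $\mathcal B_N$ preserves univariate polynomials of degree at most $e$. For such polynomials, Markov's inequality gives
$$\|\mathcal B_Np-p\|_{[0,1]}\le\frac{\|p''\|_{[0,1]}}{8N}\le\frac{\|p\|_{[0,1]}}{2S}.$$
So $\mathcal B_N$ has an inverse of norm at most $(1-\frac1{2S})^{-1}$ on this space. Inverting it in each variable, we get $P=\mathcal B_N^{\otimes S}(1+P')$ with
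$$|P'|\le\tfrac14\big(1-\tfrac1{2S}\big)^{-S}\le\tfrac12$$
on the cube. Thus $P$ has the required form, with $c_\alpha=(1+P'(\alpha/N))\prod_i\binom N{\alpha_i}$. ∎

### 3.2 Rotating the arguments

For the rest of this section, assume the hypotheses of Theorem 7. Put
$$\theta=1/D,\qquad\Delta=D^{n+1},\qquad T=(n+1)\Delta,\qquad\xi(z)=(\log|w_i(z)|)_{i\le s}.$$
We regard $\xi$ as a column and exponent vectors as rows.

Let $V\subset\mathbb C^s$ be the closure of $w(Z)$. It has dimension $k\le n$ and degree at most $\Delta$. It avoids the open set of $y\in(\mathbb C^*)^s$ with all $|\arg y_i|<\theta$.

Let $F$ be the Chow form of its projective closure $\overline V$, with columns numbered $0,\dots,s$. Write $F=\sum_\alpha F_\alpha$, where $F_\alpha\neq 0$ has degree $\alpha_i$ in column $i$ for $1\le i\le s$. Then $\sum_i\alpha_i\le T$. Let $\|\cdot\|_*$ denote the maximum modulus over matrices of operator norm at most $1$. Put
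$$m_\alpha(z)=\log\|F_\alpha\|_*-\alpha\,\xi(z),$$
$$K_1=\Delta\log(5D\sqrt{s+1})+T\log(3s),\qquad K=K_1+s\log(T+1)+1.$$
Call $\alpha$ *dominant* at $z$ if $m_\alpha(z)\ge\max_{\alpha'}m_{\alpha'}(z)-K$.

**Lemma 9.** *Let $z\in Z^\circ$ and $\psi\in\mathbb R^s$. If $\alpha\psi$ has the same value for all $\alpha$ dominant at $z$, then $|\arg(w_i(z)e^{-\mathrm i\psi_i})|>\theta/2$ for some $i$.*

*Proof.* For $y\in(\mathbb C^*)^s$ put
$$F^y(\Lambda)=F\big(\Lambda\operatorname{diag}(1,y)^{-1}\big)=\sum_\alpha y^{-\alpha}F_\alpha(\Lambda).$$
This is the Chow form of $\operatorname{diag}(1,y)^{-1}\overline V$. Averaging over diagonal unitary matrices shows that $|y^{-\alpha}|\,\|F_\alpha\|_*\le\|F^y\|_*$.

Take $y_i=w_i(z)e^{-\mathrm i\psi_i}$, and let $\alpha_0$ be dominant. The dominant terms cancel in $F^y-e^{\mathrm i\alpha_0\psi}F^{w(z)}$. Let $\mathbf 1=(1,\dots,1)\in\mathbb C^{s+1}$. Since $w(z)\in V$, we have $F^{w(z)}(\Lambda)=0$ whenever $\Lambda\mathbf 1=0$. For every such $\Lambda$ of operator norm at most $1$, therefore,
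$$|F^y(\Lambda)|\le2(T+1)^se^{-K}\|F^y\|_*<e^{-K_1}\|F^y\|_*.\tag{5}$$

Suppose that all $|\arg y_i|\le\theta/2$. We construct a matrix violating (5).

Choose $\Lambda$ attaining $\|F^y\|_*$, with rows $\Lambda_0,\dots,\Lambda_k$. After multiplying on the left by a unitary matrix, we may assume that $\Lambda_1,\dots,\Lambda_k$ annihilate $\mathbf 1$. By (F5),
$$F^y(\lambda,\Lambda_1,\dots,\Lambda_k)=c\prod_j\lambda(p^{(j)}),$$
where the $p^{(j)}$ are unit vectors representing points of $\operatorname{diag}(1,y)^{-1}\overline V$. Setting $\lambda=\Lambda_0$ shows that $|c|\ge\|F^y\|_*$.

Each $p=p^{(j)}$ satisfies $\max_i|p_i-p_0|\ge\theta|p_0|/4$. Otherwise $(y_ip_i/p_0)_i$ would be a point of $V$ with all arguments smaller than $\theta$ in modulus. Since $|p|=1$, it follows that
$$\max_i|p_i-p_0|\ge\theta/(5\sqrt{s+1}).$$

Consider $\lambda(p)=\sum_{i\ge1}a_i(p_i-p_0)$ with all $|a_i|=1$. By Jensen's formula, the mean of $\log|\lambda(p)|$ over this torus is at least $\log\max_i|p_i-p_0|$. So some such $\lambda$ satisfies
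$$\prod_j|\lambda(p^{(j)})|\ge\big(\theta/(5\sqrt{s+1})\big)^\Delta.$$
The matrix $(3s)^{-1}(\lambda,\Lambda_1,\dots,\Lambda_k)$ has operator norm at most $1$, annihilates $\mathbf 1$, and violates (5). ∎

### 3.3 A small set of monomials

Call a quantity *moderate* if its absolute value is at most $D^{2^{O(n)}}$.

**Lemma 10.** *There is a set $\mathcal M$ of moderately many Laurent monomials $\mu=c\,w^\beta$, with $c>0$ and with moderate exponents, that has the following property. For every $z\in Z^\circ$, some $\mu\in\mathcal M$ satisfies $1\le|\mu(z)|\le3$ and $|\arg\mu(z)|>\theta/2$.*

*Proof.* The *oscillation* of a function on a set is its supremum minus its infimum. A *chart* is a triple $(\Omega,J,A)$ consisting of:

- a subset $\Omega\subseteq Z^\circ$;
- a set $J\subseteq\{1,\dots,s\}$ with $|J|\le n$;
- a rational $s\times J$ matrix $A$, each of whose rows $A_i$ has order at most $\Delta$ in $\mathbb Q^J/\mathbb Z^J$.

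The chart has *size* at most $H$ if $H$ bounds the entries of $A$ and the oscillation on $\Omega$ of each coordinate of $\xi-A\xi_J$. Its *rank* is the rank of $A$. Its *index* is $[\Gamma:\mathbb Z^J]$, where $\Gamma=\mathbb Z^J+\sum_i\mathbb ZA_i$.

Put $X=(s\Delta D+1)^n$. A chart is *final* if its index is at most $X$ and, at each $z\in\Omega$, all dominant $\alpha$ give the same vector $\alpha A$. We will cover $Z^\circ$ by moderately many final charts of moderate size.

*Step 1: an initial cover.* For each $I\subseteq\{1,\dots,s\}$ with $|I|=n+1$, use (F1) to fix a nonzero relation of degree at most $\Delta$ among the $w_i$, $i\in I$. Partition $Z^\circ$ according to how the moduli of the terms are ordered within each relation. This is determined by the signs of $D^{O(n^2)}$ real polynomials of degree at most $2\Delta D$ on $\mathbb R^{2n}$. By (F3) there are $D^{O(n^3)}$ classes.

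Fix a class $\Omega$. For each $I$, subtract the exponents of the two largest terms. This gives a nonzero integer vector $\beta^I$, supported in $I$, with entries bounded by $\Delta$. By (F6), $\beta^I\xi$ has oscillation at most $(n+1)\log(\Delta+1)$ on $\Omega$.

Let $J$ be a maximal set containing the support of no $\beta^I$. Then $|J|\le n$. For $i\notin J$, some $\beta=\beta^I$ is supported in $J\cup\{i\}$ and has $\beta_i\ne0$. Put $A_i=-\beta_J/\beta_i$. For $i\in J$, let $A_i$ be the corresponding unit vector.

This gives charts of size at most $H_0=D^{O(n^2)}$. Take $H_0$ large enough to exceed also $s$, $T$, $K$ and $\Delta X$.

*Step 2: how to lower the rank.* Take a chart of size at most $H$, where $H\ge H_0$. Let $\Omega'\subseteq\Omega$. Suppose that a nonzero vector $v$ in the row space of $A$ and a positive integer $q$ satisfy:

> $(\ast)$ $qv\in\mathbb Z^J$, and $H^{O(1)}$ bounds $q$, the entries of $v$, and the oscillation of $v\xi_J$ on $\Omega'$.

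We claim that $\Omega'$ then carries a chart of smaller rank and size $H^{O(1)}$.

Let $a$ be $qv$ divided by the gcd of its entries. Choose an integer column $b$ with $ab=1$ and entries bounded by $\sum_j|a_j|$. To obtain it, take any Bézout vector and an index $j_0$ with $a_{j_0}\ne0$, reduce its other entries modulo $a_{j_0}$, and adjust entry $j_0$.

Put $A'=A(I-ba)$. The orders of the rows do not increase, and
$$\xi-A'\xi_J=(\xi-A\xi_J)+Ab\,(a\xi_J).$$
So the new chart has size $H^{O(1)}$. Since $a$ is in the row space of $A$, we have $\ker A\subseteq\ker A'$ and $b\in\ker A'\setminus\ker A$. This proves the claim.

*Step 3: subdivision.* We show that a chart of size at most $H$, where $H\ge H_0$, is covered by $H^{O(n)}$ sets satisfying $(\ast)$ and at most one final chart of size at most $H$.

*Case 1: the index exceeds $X$.* Adjoin the rows $A_1,A_2,\dots$ successively, until the subgroup they generate in $\mathbb Q^J/\mathbb Z^J$ first has order $q>X$. Then $q\le\Delta X$. Represent its $q$ elements as $\gamma A$, with $\gamma\in\{0,\dots,\Delta-1\}^s$.

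The corresponding $q$ polynomials $w^\gamma$ have degree at most $s\Delta D$. They are linearly dependent because $q>X$. Fix a nontrivial linear relation, and partition $\Omega$ according to the exponents $\gamma,\gamma'$ of its two largest terms. On each part, $(\gamma-\gamma')\xi$ has oscillation at most $\log q$, by (F6). Hence $v=(\gamma-\gamma')A\ne0$ satisfies $(\ast)$.

*Case 2: the index is $q\le X$.* The vectors $v=\alpha A$, for $\alpha$ occurring in $F$, lie in $q^{-1}\mathbb Z^J$ and have entries bounded by $TH$. So there are $H^{O(n)}$ of them. Put $M_v=\max\{m_\alpha:\alpha A=v\}$. The function
$$M_v+v\xi_J=\max_{\alpha A=v}\big(\log\|F_\alpha\|_*-\alpha(\xi-A\xi_J)\big)$$
has oscillation at most $TH$ on $\Omega$.

For $v\ne v'$, let $\Omega_{v,v'}$ be the set of points where both vectors arise from dominant exponents. There $|M_v-M_{v'}|\le K$. So $(v-v')\xi_J$ has oscillation at most $2TH+2K$ on $\Omega_{v,v'}$, and $v-v'$ satisfies $(\ast)$. The remaining points of $\Omega$ form a final chart.

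Charts of rank zero are final. After at most $n$ rounds of Steps 2 and 3, we therefore have a cover by moderately many final charts of moderate size.

*Step 4: the monomials.* Fix one of these final charts. Since $\Gamma\supseteq\mathbb Z^J$, Hermite normal form gives a basis of $\Gamma$ with entries in $[0,1]$. Let $\mathcal E$ have these basis vectors as rows. Then $|\det\mathcal E|\ge1/X$, and we can write
$$A=A'\mathcal E,\qquad\mathcal E=UA+U',$$
where $A',U,U'$ are integer matrices and $U$ has entries in $[0,\Delta)$. The entries of $U'$ are moderate. So are those of $A'$, by Cramer's rule.

Define an integer $s\times s$ matrix $E$ by $E\xi=A'(U\xi+U'\xi_J)$, with $E=0$ if $J=\emptyset$. Its image lies in the column space of $A$, and
$$\xi-E\xi=(I-A'U)(\xi-A\xi_J).$$
Let $\beta^1,\dots,\beta^s$ be the rows of $I-E$. By this identity, each $\log|w^{\beta^i}|$ has moderate oscillation on $\Omega$. So moderately many multiples $3^jw^{\beta^i}$, $j\in\mathbb Z$, suffice to bring its modulus into $[1,3]$ at every point of $\Omega$. Put these multiples in $\mathcal M$.

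For $z\in\Omega$, let $\psi=E\,(\arg w_i(z))_i$. The chart is final, so Lemma 9 applies to $\psi$. Since $\arg(w_i(z)e^{-\mathrm i\psi_i})=\arg w^{\beta^i}(z)$, one of these arguments exceeds $\theta/2$ in modulus. ∎

### 3.4 Proof of Theorem 7

If some $1+\mu$ vanishes identically on $Z^\circ$, clearing denominators finishes the proof. Otherwise let $Y$ be the closure of the image of $Z$ under the rational map $t_\mu=1/(1+\mu)$, $\mu\in\mathcal M$. Its degree is moderate by (F1).

Suppose that $1\le|\mu|\le3$ and $|\arg\mu|>\theta/2$. For $\lambda\in[0,1]$, projection onto the bisector of the directions $1$ and $-\mu$ gives
$$|t_\mu-\lambda|=\frac{|(1-\lambda)-\lambda\mu|}{|1+\mu|}\ge\frac{\sin(\theta/4)}4\ge\frac\theta{20}.$$
By Lemma 10, $Y$ has distance at least $\theta/20$ from $[0,1]^{\mathcal M}$.

Apply Lemma 8 and multiply by $\prod_\mu(1+\mu)^N$. We obtain
$$\sum_\alpha c_\alpha\prod_{\mu\in\mathcal M}\mu^{N-\alpha_\mu}=0$$
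on a dense subset of $Z$, with $N$ moderate and all $c_\alpha>0$. Multiplying by a monomial in the $w_i$ gives the required relation. ∎

## 4. Proof of Theorem 1

Change variables as in Lemma 5, and take a tower $\mathcal F$ containing the nonconstant polynomials among $g_1,\dots,g_m,h$. Put
$$\mathcal W=\{g_1,\dots,g_m,h^2\}\cup\{u^2:u\in\mathcal F\}\cup\{(x_j\pm1)^2:1\le j\le n\}.$$
Let $\mathcal P_N$ be the cone of nonnegative linear combinations of products of at most $N$ members of $\mathcal W$. Repetitions and the empty product are allowed. Since $4x_j=(x_j+1)^2-(x_j-1)^2$, every polynomial of degree at most $N$ lies in $\mathcal P_N-\mathcal P_N$.

First suppose $\mathbb K=\mathbb R$. Let $\theta$ be given by Proposition 6. Choose an integer $D=(md)^{2^{O(n)}}$ that bounds $1/\theta$, $|\mathcal W|$ and all degrees in $\mathcal W$.

An *$N$-certificate* on a subset of $\mathbb C^n$ is a polynomial $h^{2e}+p$ that vanishes on it, with $e\le N$ and $p\in\mathcal P_N$. The product of an $N$-certificate on one set and an $N'$-certificate on another is an $(N+N')$-certificate on their union.

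**Claim.** *There is $\Theta=D^{2^{O(n)}}$ such that every irreducible $Z\subseteq\mathbb C^n$ of dimension $k$ and degree at most $D^{n-k}$ has a $\Theta^{k+1}$-certificate.*

We use induction on $k$. If $h$ vanishes on $Z$, take $h^2$. Otherwise let $w_1,\dots,w_s$ be the members of $\mathcal W$ that do not vanish identically on $Z$. They include $h^2$.

Suppose that at some $z\in Z$ all $w_i(z)$ are nonzero and satisfy $|\arg w_i(z)|<\theta$. Each $u\in\mathcal F$ then either vanishes at $z$ or has $|\arg u(z)^2|<\theta$. So $u(z)$ is $\theta$-real. Also $h(z)\ne0$, and each $g_i(z)$ is zero or has positive real part. Proposition 6 gives a real solution of the system, which is a contradiction.

Theorem 7 therefore applies, with $D^n$ in place of $D$. Single out one term of the resulting relation and normalize its coefficient. We get
$$\mu+p_0=0\quad\text{on }Z,\tag{6}$$
where $\mu$ is a monomial in the $w_i$, both $\mu$ and $p_0$ lie in $\mathcal P_{\Theta_0}$, and $\Theta_0=D^{2^{O(n)}}$.

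The set $Z\cap\{w_1\cdots w_s=0\}$ has at most $D^{n+1}$ irreducible components. Each has dimension $k-1$ and degree at most $D^{n-k+1}$. Multiplying their certificates gives a $D^{n+1}\Theta^k$-certificate $\Psi$ on this set. If the set is empty, as it is when $k=0$, take $\Psi=1$.

Let $Z'$ be the union of $Z$ and its complex conjugate. By (F1), it is defined by real polynomials of degree at most $2D^n$. Since $\Psi$ and $\mu$ are real, $\Psi$ vanishes on $Z'\cap\{\mu=0\}$. By (F2),
$$\Psi^\nu=\mu a\quad\text{on }Z,$$
where $a\in\mathbb R[x]$, $\nu\le\Theta_1$, $\deg a\le(1+\deg\Psi)\Theta_1$ and $\Theta_1=D^{2^{O(n)}}$.

Write $a=a_+-a_-$ with $a_\pm\in\mathcal P_{\deg a}$. By (6), the polynomial
$$\Psi^\nu+p_0a_++\mu a_-$$
vanishes on $Z$. It is a $\Theta^{k+1}$-certificate if $\Theta\ge\Theta_0+2D^{n+2}\Theta_1$. This proves the claim.

For $Z=\mathbb C^n$ we obtain the polynomial identity
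$$h^{2e}+p=0,\qquad e\le N_0,\quad p\in\mathcal P_{N_0},\quad N_0=\Theta^{n+1}=(md)^{2^{O(n)}}.\tag{7}$$

For fixed $n,m,d$, we have proved that (7) holds for every infeasible system and every tower containing it within the bounds of Lemma 5. This is a first-order statement about ordered fields. By Tarski's transfer principle it holds over $R$.

For fixed $e$, identity (7) asks for a nonnegative solution of a linear system with coefficients in $\mathbb K$. The system has at most $(DN_0+1)^n=(md)^{2^{O(n)}}$ equations. It is solvable over $R$, so it has a basic feasible solution. Such a solution has no more nonzero entries than there are equations, and it lies in $\mathbb K$ by Cramer's rule. Collecting square factors and undoing the change of variables gives (1).

For integer input, Lemma 5 shows that the linear system has bit size $\tau(md)^{2^{O(n)}}$. Cramer's rule gives a bound of the same form for the basic solution. ∎

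## 5. Proof of Theorem 3

Write $p\preceq_r q$ if $q-p\in Q_r$. Multiplication by a sum of squares of degree $k$ maps $Q_r$ into $Q_{r+k}$. For polynomials $u_i$, put $u_I=\prod_{i\in I}u_i$.

The plan is to convert (1) into a certificate in $Q_r$. We remove products of constraints by Newman's construction [16], and denominators by Chebyshev polynomials. These two devices are used for the same purpose by Zhao and Gan [20]. We give full proofs because we need every loss to be polynomial.

### 5.1 Four lemmas

**Lemma 11.** *If $\deg p\le k$ and $c\ge(k+1)^n\|p\|$, with $c>0$, then $c^2-p^2$ and $c\pm p$ lie in $Q_{2k}$.*

*Proof.* Assume $p\neq0$. Regard $p$ as a function on the sphere $x_0^2+|x|^2=1$, equipped with its uniform probability measure. Extend $p/\|p\|_{L^2}$ to an orthonormal basis of the polynomial functions of degree at most $k$. By rotation invariance, the squares of the basis elements sum to the dimension, which is at most $(k+1)^{2n}$.

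Average this identity over $x_0\mapsto-x_0$ and substitute $x_0^2=1-|x|^2$. This gives $c^2-p^2\in Q_{2k}$. Finally, $2c(c\pm p)=(c\pm p)^2+c^2-p^2$. ∎

**Lemma 12.** *In case (a), there are $(nmd)^{O(1)}$ vectors $v_i\in\mathbb Z[x]^m$, of degree at most $md$ and bit size $\tau(nmd)^{O(1)}$, such that $G(x)\succeq0$ if and only if $(v_i^\top Gv_i)(x)\ge0$ for all $i$.*

*Proof.* For $U\in\{1,\dots,4m^2\}^{m\times m}$, let $\delta_k^U$ be the $k$th leading principal minor of $U^\top GU$, with $\delta_0^U=1$. Take the last column of the adjugate of the leading $k\times k$ block, pad it with zeros, and multiply by $U$. The resulting vector $v$ satisfies $v^\top Gv=\delta_k^U\delta_{k-1}^U$.

Call $U$ *good* at $x$ if $\delta_k^U(x)\ne0$ for all $k\le\operatorname{rank}G(x)$. Suppose $U$ is good and all the products $\delta_k^U\delta_{k-1}^U$ are nonnegative at $x$. Then $G(x)$ is positive definite on a subspace whose dimension equals its rank. Hence $G(x)\succeq0$.

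For each $x$, goodness is the nonvanishing of a nonzero polynomial in $U$ of degree at most $2m^2$. By the Schwartz–Zippel lemma, at least half of all $U$ are good.

The set of good $U$ depends only on the sign pattern of all the $\delta_k^U$ at $x$. By (F3) there are $\exp((nmd)^{O(1)})$ patterns. Repeatedly choose a $U$ that is good for at least half of the remaining patterns. After $(nmd)^{O(1)}$ choices, none remain. ∎

**Lemma 13.** *Let $\eta=2^{-J}$, where $J\ge1$ is an integer. Suppose that $u_1,\dots,u_S$ have degree at most $\rho$, that $\|u_i\|\le1$, and that $\eta\preceq_\rho u_i\preceq_\rho1$. Then there is a polynomial $W$ such that $W-1$ is a sum of squares, $\log\|W\|=O(S^2J^2)$, and $Wu_I\in Q_r$ for all $I$, where $r=O(\rho S^2J)$ and $\deg W\le r$.*

*Proof.* Put $P(t)=\prod_{j=0}^J(1+2^jt)^{2S}$. For each $t\in[\eta,1]$, some $2^jt$ lies in $[1,2]$. Hence $P(-t)\le9^{-S}P(t)$ on that interval.

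By the Markov–Lukács theorem, $9^{-S}P(t)-P(-t)=(t-\eta)\sigma_1+(1-t)\sigma_2$, with sums of squares $\sigma_1,\sigma_2$ of degree at most $\deg P$. So the squares $P_i=P(u_i)$ and $N_i=P(-u_i)$ satisfy $N_i\preceq_{O(\rho SJ)}9^{-S}P_i$.

Replacing one factor at a time gives $N_{I'}P_{I\setminus I'}\preceq_r9^{-S}P_I$ for every nonempty $I'\subseteq I$. Expanding the product, we get
$$\prod_{i\in I}(P_i-N_i)\succeq_r(1-2^S9^{-S})P_I\succeq_r0.$$

The polynomial $\omega(t)=(P(t)-P(-t))/t$ is even, has nonnegative coefficients, and has $\omega(0)\ge1$. Put $W=\prod_i\omega(u_i)$. Then $W-1$ is a sum of squares, $\|W\|\le P(1)^S$, and
$$Wu_I=\prod_{i\notin I}\omega(u_i)\prod_{i\in I}(P_i-N_i)\in Q_r.\qquad∎$$

**Lemma 14.** *Let $\deg F\le d$, $M\ge1$ and $0<\epsilon\le1/2$. If $1-F^2$, $q$, $M-q$ and $Fq-1$ lie in $Q_\rho$, then $F+2\epsilon\in Q_r$ with $r=\rho+O(d\epsilon^{-1/2}\log(M/\epsilon))$.*

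*Proof.* Let $T_k$ be the Chebyshev polynomial. Choose $k=O(\epsilon^{-1/2}\log(M/\epsilon))$ with $T_k(1+\epsilon)^2\ge3M/\epsilon$, and put $p(t)=T_k(1-t)$. We claim that
$$2+t^{4k+2}-tp(t)^2\qquad\text{and}\qquad t+\epsilon+\frac{\epsilon}{3M}p(t)^2$$
are nonnegative on $\mathbb R$, and hence are sums of squares.

For the first, use $|p|\le1$ on $[0,2]$ and $|p(t)|\le t^{2k}$ for $t\ge2$. For the second, $T_k(y)/y$ is nondecreasing for $y\ge1$. So $p(t)^2\ge(3M/\epsilon)(1-t)^2/4\ge(3M/\epsilon)|t|$ when $t\le-\epsilon$.

The first sum of squares and the hypotheses give
$$p(F)^2\preceq_r qFp(F)^2\preceq_r q(2+F^{4k+2})\preceq_r M(2+F^{4k+2})\preceq_r3M.$$
Substituting $t=F$ in the second finishes the proof. ∎

### 5.2 Integer coefficients

We prove (a). Below, $\Theta$ denotes a quantity $(md)^{2^{O(n)}}$ that may change from line to line. We may assume $f\ne0$.

Markov's inequality on the ball says that $|\nabla p|\le d^2\|p\|$ when $\deg p\le d$. So the coefficients of $p$ are bounded by $d^{2d}\|p\|$. In particular,
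$$d^{-2d}\le\|f\|\le(d+1)^n2^\tau.$$
Choose a rational $b$ of bit size at most $\Theta\ell$ with $f_{\min}-\varepsilon\|f\|/2\le b<f_{\min}$. Choose a power of two $\Lambda$ between $3(d+1)^n\|f\|$ and $6(d+1)^n\|f\|$. Then $F=(f-b)/\Lambda$ is positive on $\mathcal X$, and $1-F^2\in Q_{2d}$ by Lemma 11.

Let $g_1,\dots,g_S$ consist of $1-|x|^2$ and the polynomials of Lemma 12. Scale them by a factor $2^{-\Theta\ell}$ so that $\|g_i\|\le1/2$ and, by Lemma 11, $g_i\preceq_\Theta1/2$.

The system $g_i\ge0$, $-F\ge0$ is infeasible. Theorem 1, with $h=1$, gives
$$F\sum_I\sigma'_Ig_I=1+\sum_I\sigma_Ig_I.$$
There are at most $\Theta$ nonzero terms. The sums of squares $\sigma_I,\sigma_I'$ have degree at most $\Theta$ and norm at most $2^{\Theta\ell}$.

Put $u_i=g_i+2^{-J}$, so that $\|u_I-g_I\|\le S2^{-J}$. Then
$$F\sum_I\sigma'_Iu_I=1+E+\sum_I\sigma_Iu_I,\qquad\deg E\le\Theta,\quad\|E\|\le2^{\Theta\ell-J}.$$
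For a suitable $J\le\Theta\ell$, Lemma 11 gives $\frac12+E\in Q_\Theta$.

Take $W$ from Lemma 13 and put $q=2W\sum_I\sigma'_Iu_I$. Then $q\in Q_{\Theta\ell}$, and
$$Fq-1=(W-1)+2W(\tfrac12+E)+2\sum_I\sigma_IWu_I\in Q_{\Theta\ell}.$$
By Lemma 11, $M-q\in Q_{\Theta\ell}$ for some $M\ge1$ with $\log M\le\Theta\ell^2$.

Apply Lemma 14 with $\epsilon=\varepsilon\|f\|/(4\Lambda)\ge\varepsilon/\Theta$. It gives $f-b+\varepsilon\|f\|/2\in Q_r$ with $r\le\Theta\varepsilon^{-1/2}\ell^2$. Adding a nonnegative constant proves (a).

### 5.3 Real coefficients

We prove (b). Normalize $\|f\|=1$ and put $\eta=(\varepsilon/(4cd^2))^{1/L}$. By rounding, choose $\tilde f$ and a symmetric $\tilde G=G+\frac\eta2I+E$, with dyadic coefficients of bit size at most $\Theta\ell$, such that
$$(d+1)^n\|f-\tilde f\|\le\varepsilon/8,\qquad(d+1)^n\|E_{ij}\|\le\kappa:=\eta/(2m).$$
For every polynomial vector $v$,
$$v^\top(\tilde G-G)v=\tfrac14\sum_{i,j}\big[(\kappa+E_{ij})(v_i+v_j)^2+(\kappa-E_{ij})(v_i-v_j)^2\big].$$
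Thus $Q_r(\tilde G)\subseteq Q_{r+2d}(G)$ by Lemma 11.

On the ball, $G\preceq\tilde G\preceq G+\eta I$. So the feasible set of $\tilde G$ contains $\mathcal X$ and lies within distance $\varepsilon/(4d^2)$ of it. The minimum $\tilde f_{\min}$ of $\tilde f$ on this set is therefore at least $f_{\min}-3\varepsilon/8$.

Apply (a) to integer multiples of $\tilde f$ and $\tilde G$, with accuracy $\varepsilon/4$. Since $\|\tilde f\|\le2$, we get $\tilde f-\tilde f_{\min}+\varepsilon/2\in Q_r(\tilde G)$ with $r\le\Theta\varepsilon^{-1/2}\ell^2$. Adding $f-\tilde f+\varepsilon/8\in Q_{2d}$ and a nonnegative constant proves (b). ∎

**Remark.** The certificate in (a) uses only the ball constraint and the polynomially many scalar constraints of Lemma 12, with scalar sum-of-squares multipliers. So the bound also holds for a hierarchy with no Kronecker-product blocks. Avoiding such blocks was a goal of [19], although the hierarchy proposed there is a different one.
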